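# Limit laws for the empirical transportation cost without regularity assumptions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the quadratic transportation cost between an empirical measure drawn from $P$ and a probability $Q$ on $\mathbb R^d$, with no smoothness assumption on either law. In every dimension, fourth moments and uniqueness of the optimal transportation potential give a CLT with convergence of variances. For $d\le4$ we find the limit law, centered at the true cost, for all $P,Q$ satisfying a sharp tail condition. It is Gaussian exactly when the potential is unique, and for $d=4$ it carries an explicit shift. For $d\ge5$ we compute the leading term of the bias, and we show that the fluctuations may have no limit law, even for compact supports.

## 1. Introduction

Let $P$ and $Q$ be probabilities on $\mathbb R^d$ with finite second moments, and let $P_n$ be the empirical measure of an i.i.d. sample $X_1,\dots,X_n$ from $P$. This paper is about the limit law of $T_n=\mathcal W_2^2(P_n,Q)$. Its population counterpart has the dual form
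$$T=\mathcal W_2^2(P,Q)=\max\Big\{\int f\,dP+\int g\,dQ:\ f(x)+g(y)\le|x-y|^2\Big\}.$$
We call a maximizing $f$ a *potential*, and write $\mathcal S$ for the set of potentials with $\int f\,dP=0$, modulo $P$-null sets. The potential is *unique* if $\mathcal S$ has a single element $f_0$.

Del Barrio and Loubes [6, Theorem 4.1] proved that
$$\sqrt n\,(T_n-ET_n)\to_w N(0,\sigma^2(P,Q)),\qquad \sigma^2(P,Q)=\operatorname{Var}_P f_0,\tag{1.1}$$
with convergence of variances and a two-sample version. They assumed moments of order $4+\delta$ and positive densities in the interior of convex supports. Del Barrio, González-Sanz and Loubes [4] extended (1.1) to strictly convex costs. For the quadratic cost they need fourth moments and a density on a connected open set with negligible boundary, but at that moment order their method does not give convergence of variances (see the survey [5]). In both papers the regularity assumptions imply uniqueness of the potential. Other criteria for uniqueness are in [10, 22].

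Centering at $T$ is harder. For finite supports [21], and for compact supports with $d\le3$ [14], $\sqrt n(T_n-T)$ converges to the supremum over $\mathcal S$ of a Gaussian process. For $d\ge5$ the bias $ET_n-T$ is $O(n^{-2/d})$. For $d=4$ the known bounds for general laws carry a logarithmic factor [3, 11, 17]. Exact asymptotics of the bias are known when $P=Q$ [12], under regularity assumptions if $d\le4$, and for smooth $P\ne Q$ in the plane [25]. Finer fluctuations for the uniform law on the torus, where $\sigma^2=0$, are the subject of [8, 9] and are not treated here.

This leaves a natural question. Does $\sqrt n(T_n-ET_n)$ have a limit law for *all* $P,Q$ with light enough tails, Gaussian exactly when the potential is unique? We show that the answer is yes for $d\le4$ and no for $d\ge5$.

To state the results, let $p,q$ be the densities of the absolutely continuous parts of $P,Q$, set to $+\infty$ on Lebesgue-null sets carrying the singular parts. For an optimal plan $\pi$ put
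$$\mathcal I=\int\big(p(x)q(y)\big)^{-1/d}\,d\pi(x,y).$$
Let $\beta_d$ be the limit of $n^{2/d}ET_n$ when $P=Q$ is uniform on the unit cube, and let $\mathbb G$ be the $P$-Brownian bridge. Our tail condition is
$$\int_0^\infty t\,\sqrt{P(|x|>t)+Q(|y|>t)}\;dt<\infty.\tag{T}$$
It follows from moments of order $4+\delta$ and implies moments of order $4$. We prove the following.

* In every dimension, uniqueness and fourth moments give (1.1), convergence of variances and the two-sample version (Theorem 5.1).
* If $d\le4$, then (T) alone gives (Theorem 5.2)
$$\sqrt n\,(T_n-T)\to_w\ \sup_{f\in\mathcal S}\mathbb Gf+\beta_4\,\mathcal I\,\mathbf 1_{\{d=4\}}.$$
The limit is Gaussian if and only if the potential is unique. The proof removes the logarithm from the Fournier–Guillin bound in dimension four (Theorem 4.3).
* If $d\ge5$, then (T) gives $n^{2/d}(T_n-T)\to\beta_d\,\mathcal I$ in $L^2$ (Theorem 5.2). However, $\sqrt n(T_n-ET_n)$ may have no limit law (Theorem 5.3).

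Section 2 describes potentials through the midpoints $(x+y)/2$ of the optimal plan. These are Minty's coordinates [18], used for entropic transport in [15]. They turn the problem into one with equal marginals, whose cost is the duality gap. Such a reduction appears for regular transport maps in [16, 25], and midpoints make the regularity unnecessary. Section 3 follows the Efron–Stein linearization of [6]. Section 4 combines dyadic decompositions [7, 11] and sub- and superadditivity [2] with a stopping-time argument. It relies on a theorem of Goldman, Huesmann and Trevisan [12]. Section 5 contains the limit theorems and a counterexample inspired by Whitney's function that is not constant on an arc of critical points [24].

## 2. Optimal transportation potentials in midpoint coordinates

We write $W=\mathcal W_2^2$, $\mu f=\int f\,d\mu$, and $\mathcal T_c$ for the optimal transportation cost with cost function $c$. The total variation norm is $\|\cdot\|$, and $|A|$ is the Lebesgue measure of $A$.

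A *conjugate pair* is a pair $f=|\cdot|^2-2\varphi$, $g=|\cdot|^2-2\varphi^*$ with $\varphi$ proper, lower semicontinuous and convex. It satisfies $f(x)+g(y)\le|x-y|^2$, with equality if and only if $y\in\partial\varphi(x)$. Dual maximizers exist and agree a.s. with conjugate pairs. A conjugate pair is optimal if and only if the graph of $\partial\varphi$ contains the support of an optimal plan, in which case it contains the support of every optimal plan [23, Chapter 5].

Let $\mathcal U$ be the set of functions on $\mathbb R^d$ with $1$-Lipschitz gradient. For $u\in\mathcal U$ put $x_u(z)=z-\nabla u(z)$ and $y_u(z)=z+\nabla u(z)$.

**Lemma 2.1.** *Conjugate pairs correspond bijectively to functions $u\in\mathcal U$, in such a way that the graph of $\partial\varphi$ is $\{(x_u(z),y_u(z)):z\in\mathbb R^d\}$ and*
$$f\circ x_u=2|\nabla u|^2-4u,\qquad g\circ y_u=2|\nabla u|^2+4u.\tag{2.1}$$
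*If $u_0$ corresponds to $(f_0,g_0)$ and $v=u_0-u$, then*
$$(f-f_0)\circ x_{u_0}\le4v-|\nabla v|^2,\qquad (g-g_0)\circ y_{u_0}\le-4v-|\nabla v|^2.\tag{2.2}$$

**Proof.** By [19], the map $\varphi\mapsto\Phi$, $\Phi(w)=\min_x\{\varphi(x)+\frac12|w-x|^2\}$, is a bijection onto the convex functions with $1$-Lipschitz gradient. Moreover $y\in\partial\varphi(x)$ if and only if $y=\nabla\Phi(x+y)$, and then $\Phi(x+y)=\varphi(x)+\frac12|y|^2$. Setting $u(z)=\frac12\Phi(2z)-\frac12|z|^2$ gives the first assertion. For (2.2), insert (2.1) into $f\circ x_{u_0}\le|x_{u_0}-y_u|^2-g\circ y_u$ and into the symmetric inequality. □

The choice $u_0=0$ gives, for probabilities $\mu,\mu'$ with bounded supports,
$$W(\mu',\mu)\le\sup_{u\in\mathcal U}\big\{4(\mu-\mu')u-\mu|\nabla u|^2\big\}.\tag{2.3}$$

Fix an optimal plan $\pi$ for $(P,Q)$. Let $\nu$ be the law of $(x+y)/2$ under $\pi$, let $\Sigma$ be its support, and let $\rho$ be the density of its absolutely continuous part. A pair is optimal exactly when $\nabla u((x+y)/2)=(y-x)/2$ on the support of $\pi$. Hence, on $\Sigma$, the maps $x=x_u$ and $y=y_u$ are the same for all optimal pairs, and $\pi=(x,y)_\#\nu$.

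We may therefore take $X_i=x(Z_i)$ with $Z_i$ i.i.d. of law $\nu$. We identify $f$ and $g$ with the functions $f\circ x$ and $g\circ y$ on $\Sigma$. By (2.1), $\mathcal S$ is convex and has an envelope $C(1+|z|^2)$. Any two optimal pairs satisfy
$$f-f_0=g_0-g=4(u_0-u)\quad\text{on }\Sigma.\tag{2.4}$$
In particular, uniqueness is symmetric in $P$ and $Q$.

The *gap* of an optimal pair is
$$k(z,z')=|x_u(z)-y_u(z')|^2-f(x_u(z))-g(y_u(z')),\qquad z,z'\in\mathbb R^d.$$
At points where $\nabla u$ is differentiable, hence almost everywhere, put $B=\mathrm{Id}-(D^2u)^2\ge0$.

**Lemma 2.2.**

*(a) If $\mu,\mu'$ are probabilities on $\Sigma$ with finite second moments, then $W(x_\#\mu,y_\#\mu')=\mu f+\mu'g+\mathcal T_k(\mu,\mu')$.*

*(b) $0\le k(z,z')\le2|z-z'|^2$.*

*(c) Where $B(z)$ is defined, $k(z,z+h)$ and $k(z+h,z)$ both equal $\langle B(z)h,h\rangle+o(|h|^2)$. If $\det B(z)>0$, both are bounded away from $0$ when $h$ is.*

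*(d) $\mathcal I=\int\rho^{1-2/d}(\det B)^{1/d}\,dz$.*

**Proof.** By the gluing lemma, the couplings of $x_\#\mu$ and $y_\#\mu'$ are exactly the images of the couplings of $\mu$ and $\mu'$. This gives (a).

With $z'=z+h$, (2.1) gives
$$k(z,z')=|h|^2-|\nabla u(z')-\nabla u(z)|^2+\big[2h\cdot(\nabla u(z)+\nabla u(z'))-4(u(z')-u(z))\big].$$
The bracket changes sign when $z$ and $z'$ are exchanged. Since $k\ge0$, (b) follows. By Taylor's formula the bracket is $o(|h|^2)$, which gives the expansion in (c).

The fibers of $x_u$ are convex, because $\partial\varphi$ has convex values. So if $\mathrm{Id}-D^2u(z)$ is invertible, the fiber through $z$ is $\{z\}$, that is, $\partial\varphi(x_u(z))=\{y_u(z)\}$. The symmetric statement holds for $y_u$.

Suppose now that $\det B(z)>0$ and $k(z,z_j)\to0$. Then $y_u(z_j)$ is a minimizing sequence for the convex function $y\mapsto\varphi^*(y)-x_u(z)\cdot y$, whose only minimizer is $y_u(z)$. Hence $y_u(z_j)\to y_u(z)$. As $\partial\varphi^*(y_u(z))$ is a singleton, also $x_u(z_j)\to x_u(z)$ [20, Theorem 25.1, Corollary 24.5.1]. Thus $z_j\to z$. The case $k(z_j,z)\to0$ is symmetric, and (c) is proved.

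For (d), let $N$ be a Lebesgue-null set that carries the singular part of $\nu$ and contains the points where $B$ is undefined. Let $F_\pm=\{z\notin N:\det(\mathrm{Id}\pm D^2u(z))>0\}$. By the area formula, $x_u$ maps the complement of $F_-$ into a null set, so $p\circ x=\infty$ $\nu$-a.e. there. On $F_-$ the map $x_u$ is injective, so $p\circ x=\rho/\det(\mathrm{Id}-D^2u)$ $\nu$-a.e. there. The same holds for $q\circ y$ with $F_+$. The integrand of $\mathcal I$ is therefore $(\det B/\rho^2)^{1/d}$ on $F_+\cap F_-$ and $0$ elsewhere. □

The next stability result needs no regularity.

**Lemma 2.3.** *Let $\nu_n,\nu_n'$ be probabilities on $\Sigma$ that converge to $\nu$ in $\mathcal W_2$, and let $(f_0,g_0)$ be optimal for $(P,Q)$. Let $(f_n,g_n)$ be optimal for $(x_\#\nu_n,y_\#\nu_n')$, normalized so that $u_n=u_0$ at a fixed point of $\Sigma$. Every subsequence has a further subsequence along which, for some pair $(f,g)$ optimal for $(P,Q)$,*
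$$\nu_n|f_n-f|+\nu_n'|g_n-g|\to0\qquad\text{and}\qquad\limsup f_n\le f\ \text{ on }\Sigma.$$
*If the potential is unique, this holds along the whole sequence with $(f,g)=(f_0,g_0)$.*

**Proof.** For $(x,y)$ in the graph of $\partial\varphi_n$ we have $|\nabla u_n(0)|\le\frac12|y-x|+\frac12|x+y|$. Integration against an optimal plan shows that $\nabla u_n(0)$ is bounded. So $v_n=u_0-u_n$ satisfies $|v_n|\le C(1+|z|^2)$. By Arzelà–Ascoli, $v_n\to v=u_0-u$ in $C^1_{\rm loc}$ along a subsequence, with $u\in\mathcal U$.

By (2.2), the functions $s_n=f_0+4v_n-f_n$ and $s_n'=g_0-4v_n-g_n$ are at least $|\nabla v_n|^2$ on $\Sigma$. Optimality of $(f_n,g_n)$ gives
$$\nu_ns_n+\nu_n's_n'\le4(\nu_n-\nu_n')v_n\to0.$$
Hence $\nabla v=0$ on $\Sigma$, and $u$ corresponds to an optimal pair $(f,g)$. By (2.4), $f_n-f=4(v_n-v)-s_n$ and $g_n-g=-4(v_n-v)-s_n'$, which gives the claims.

Under uniqueness, the continuous function $v$ is $\nu$-a.s. constant and vanishes at a point of $\Sigma$. It therefore vanishes on $\Sigma$. □

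## 3. Variance bounds

Let $X^*$ and $Y^*$ be the nonincreasing rearrangements on $(0,1)$ of $|X|$ and $|Y|$, where $X\sim P$ and $Y\sim Q$. We assume
$$E|X|^4<\infty,\qquad E|Y|^2<\infty,\qquad\int_0^1(X^*Y^*)^2\,dt<\infty.\tag{M}$$
This holds if both laws have fourth moments. It also holds if $P$ has bounded support and $Q$ has only a second moment.

By the Hardy–Littlewood inequality, $E[|X|^2|Y|^2\mathbf 1_A]\le\int_0^{\Pr(A)}(X^*Y^*)^2$ for every coupling and every event $A$. Thus $|X|^2|Y|^2$ is uniformly integrable over all couplings. On the graph of $\partial\varphi$ we have $|\varphi(x)-\varphi(x_0)|\le|x-x_0|(|y|+|y_0|)$, so all potentials lie in $L^2(P)$.

Below, $Q_m$ is the empirical measure of an independent sample of size $m$ from $Q$.

**Theorem 3.1.** *Under (M), the sequence $n(T_n-ET_n)^2$ is uniformly integrable. If the potential is unique, then $n\operatorname{Var}(T_n-P_nf_0)\to0$. If, in addition, $Q$ has a fourth moment, then as $n,m\to\infty$*
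$$\tfrac{nm}{n+m}\operatorname{Var}\big(W(P_n,Q_m)-P_nf_0-Q_mg_0\big)\to0.$$

**Proof.** Let $\hat Q$ stand for $Q$ or $Q_m$. Obtain $P_n'$ from $P_n$ by replacing $X_1$ with an independent copy $X_1'$, and set $D=n(W(P_n,\hat Q)-W(P_n',\hat Q))$. The law of $D$ is symmetric.

Choose an optimal plan for $(P_n',\hat Q)$ as a measurable function of these two measures. Draw $Y$ from its conditional law at $X_1'$, and let $\bar y$ be the mean of that law. By exchangeability, $Y\sim Q$. For a probability $\zeta$, spread the mass $1/n$ at $X_1'$ according to $\zeta$ and keep its destination. This gives
$$n\Big[W\big(P_n'+\tfrac1n(\zeta-\delta_{X_1'}),\hat Q\big)-W(P_n',\hat Q)\Big]\le\int\big(|x|^2-|X_1'|^2-2(x-X_1')\cdot\bar y\big)\,d\zeta(x).\tag{3.1}$$
Taking $\zeta=\delta_{X_1}$ we get $D\le|X_1|^2+2(|X_1|+|X_1'|)|\bar y|$. By Jensen's inequality and symmetry, $D^2$ is uniformly integrable.

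The martingale differences of $nT_n$ are conditional expectations of copies of $D$, so their squares are uniformly integrable too. Truncate them at a high level and recenter. This writes $\sqrt n(T_n-ET_n)$ as the sum of a term bounded in $L^4$ and a term uniformly small in $L^2$, and proves the first claim.

Now assume uniqueness, and let $D_0=D-f_0(X_1)+f_0(X_1')$. By the Efron–Stein inequality, the sample from $P$ contributes at most $ED_0^2/(2n)$ to the variance in question. The sample from $Q$ is handled symmetrically. Since $D_0$ is symmetric with uniformly integrable square, it suffices to show that $(D_0)_+\to0$ in probability.

Fix $r>0$ and let $\zeta$ be $P_n$ conditioned on the ball of radius $r$ around $X_1'$. Almost surely, this is defined for large $n$. The measure in (3.1) equals $P_n+\frac1n(\zeta-\delta_{X_1})$. Testing it with an optimal pair $(f_n,g_n)$ for $(P_n,\hat Q)$ shows that its cost is at least $W(P_n,\hat Q)+\frac1n(\zeta f_n-f_n(X_1))$. Therefore
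$$D_0\le(f_n-f_0)(X_1)+\big(f_0(X_1')-\zeta f_n\big)+r\big(2|X_1'|+r+2|\bar y|\big).$$
By Lemma 2.3, the first term has a nonpositive upper limit a.s. By the same lemma and the law of large numbers, $\zeta f_n$ converges a.s. to the $P$-average of $f_0$ over the ball. As $r\to0$, this average tends to $f_0(X_1')$ a.s., by the Besicovitch differentiation theorem. The last term has mean $O(r)$, uniformly in $n$. This completes the proof. □

## 4. Bias bounds

In this section $d\ge4$, $\alpha=2/d$, and $\lambda$ is the uniform law on $[0,1)^d$. For a probability $\mu$, let $\mu_n$ be its empirical measure, and put $e_n(\mu)=EW(\mu_n,\mu)$ and $\mu^A=\mu(\cdot\,|A)$. Given a finite partition, set $\bar\mu_n=\sum_A\mu_n(A)\mu^A$ and $N_A=n\mu_n(A)$. Transporting within each cell gives
$$EW(\mu_n,\bar\mu_n)\le\sum_AE\Big[\frac{N_A}{n}\,e_{N_A}(\mu^A)\Big],\qquad\text{where}\quad EN_A^{1-\alpha}\le(n\mu(A))^{1-\alpha}.\tag{4.1}$$
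The same bound holds for any other cost.

For an open cube $\Omega$, let $Wb_\Omega(\mu,\mu')$ be the infimum of $\int|z-z'|^2d\gamma$ over measures $\gamma$ on $\bar\Omega\times\bar\Omega$ whose marginals agree with $\mu$ and $\mu'$ on $\Omega$. We use the following known result.

**Theorem 4.1** ([12, Theorems 1.1 and 1.2]). *There is $\beta_d\in(0,\infty)$ such that $n^\alpha e_n(\lambda)\to\beta_d$. If $\mathcal N$ is a Poisson process of unit intensity, then also $L^{-d}E\,Wb_{(0,L)^d}(\mathcal N,\mathrm{Leb})\to\beta_d$ as $L\to\infty$.*

In [12], Lebesgue measure is rescaled to have the same mass as $\mathcal N$ in the cube. This does not affect the limit [13, Section 4].

Let $\mu$ be a probability on $[0,1)^d$ and let $\ell\le\frac12$ be a power of $2$. Write $s_D$ for the side of a dyadic cube $D$, and call $D$ *balanced* if $\frac12\le\mu(D)/|D|\le2$. Let $\mathcal R$ be the set of dyadic cubes with side greater than $\ell$ that are balanced together with all their ancestors. The *leaves* are the children of cubes of $\mathcal R$ that are not in $\mathcal R$. They partition $[0,1)^d$, and each is unbalanced or has side $\ell$.

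Put $\eta=\|\mu-\lambda\|$ and $\eta_D=\|\mu^D-\lambda^D\|$, with $\eta_D=0$ if $\mu(D)=0$. The triangle inequality gives $|D|\eta_D\le2|\mu-\lambda|(D)$, so $\sum_D|D|\eta_D\le2\eta$ when $D$ ranges over the leaves.

**Lemma 4.2.** *For the partition into leaves, with $L=n\ell^d$ and $C$ depending only on $d$,*
$$n^\alpha EW(\bar\mu_n,\mu)\le C\big(L^{\alpha-1}+\eta L^{\alpha-1/2}\big).$$

**Proof.** We use (2.3). Fix $u\in\mathcal U$ and let $\phi=|\nabla u|$, which is $1$-Lipschitz. Put $\xi_D=(\mu_n-\mu)(D)$ and
$$V=\sum_{R\in\mathcal R}s_R^{1-d}\Big(\sum_{D\text{ child of }R}|\xi_D|\Big)\mathbf 1_R.$$
Let $s(z)$ and $\eta(z)$ be the values of $s_D$ and $\eta_D$ for the leaf containing $z$. Since $E\xi_D^2\le2|R|/n$ for a child $D$ of $R\in\mathcal R$, summing a geometric series gives
$$\big(EV(z)^2\big)^{1/2}\le Cn^{-1/2}s(z)^{1-d/2}.\tag{4.2}$$

By telescoping,
$$(\bar\mu_n-\mu)u=\sum_{R\in\mathcal R}\ \sum_{D\text{ child of }R}\xi_D(\lambda^Du-\lambda^Ru)+\sum_{D\text{ leaf}}\xi_D(\mu^Du-\lambda^Du).$$
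In the first sum, Poincaré's inequality gives $|\lambda^Du-\lambda^Ru|\le Cs_R^{1-d}\int_R\phi$. In the second, $|\mu^Du-\lambda^Du|\le C\eta_Ds_D(\lambda^D\phi+s_D)$, and $|\xi_D|\le Cs_D^{d-1}V$ on $D$. Hence
$$|(\bar\mu_n-\mu)u|\le C\int V\phi\,dz+C\int V(z)s(z)\eta(z)\,dz.$$

We split the first integral over three sets. Let $G_1=\{\phi\ge4\sqrt d\,s\}$, and consider the maximal cubes $R\in\mathcal R$ with $\sup_R\phi\ge2\sqrt d\,s_R$. They are disjoint. They cover $G_1$, because the parent of a leaf that meets $G_1$ satisfies this inequality. On each of them $\inf\phi\ge\frac12\sup\phi$ and $\mu(R)\ge\frac12|R|$. Thus $\int_{G_1}\phi^2dz\le8\mu\phi^2$.

Let $G_2$ be the set where the absolutely continuous part of $\mu$ has density at least $\frac12$. Then $\int_{G_2}\phi^2dz\le2\mu\phi^2$. The remaining set has measure at most $2\eta$, and $\phi\le4\sqrt d\,s$ on it.

By the Cauchy–Schwarz and Young inequalities,
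$$4|(\bar\mu_n-\mu)u|-\mu\phi^2\le C\int V^2dz+C\int V(z)s(z)\big(\eta(z)+\mathbf 1_{G_2^c}(z)\big)\,dz.$$
The right side does not depend on $u$. By (4.2), $s\ge\ell$ and $d\ge4$, its expectation is at most $C(\ell^{2-d}n^{-1}+\eta\,\ell^{2-d/2}n^{-1/2})$. This is the stated bound. □

For $d\ge5$, parts (a) and (b) of the next theorem are classical [7, 11]. For $d=4$ they remove the logarithmic factor. Let $S_0=\{|z|<1\}$ and $S_j=\{2^{j-1}\le|z|<2^j\}$ for $j\ge1$.

**Theorem 4.3.** *There is $C$, depending only on $d\ge4$, such that the following hold.*

*(a) $e_n(\mu)\le Cn^{-\alpha}$ for every probability $\mu$ on $[0,1)^d$.*

*(b) $e_n(\mu)\le Cn^{-\alpha}\sum_j4^j\mu(S_j)^{1-\alpha}$ for every probability $\mu$ on $\mathbb R^d$.*

*(c) For $\mu$ on $[0,1)^d$, $\limsup n^\alpha e_n(\mu)\le\beta_d+\omega(\|\mu-\lambda\|)$, where $\omega$ is bounded and $\omega(\eta)\to0$ as $\eta\to0$.*

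**Proof.** (a) Fix $n$ and let $K=\max_{m\le n}\sup_\mu m^\alpha e_m(\mu)$, which is finite. Given $m\le n$ and $\mu$, choose $\ell\in(\frac14m^{-1/d},\frac12m^{-1/d}]$. By strict concavity of $t^{1-\alpha}$, there is $\theta=\theta(d)<1$ such that every unbalanced cube satisfies
$$|D|^\alpha\mu(D)^{1-\alpha}\le\theta\big(\alpha|D|+(1-\alpha)\mu(D)\big).$$
By scaling, the unbalanced leaves contribute at most $\theta Km^{-\alpha}$ to (4.1). The other leaves contribute at most $d\ell^2$. Lemma 4.2 and the triangle inequality for $\mathcal W_2$ now give $\sqrt K\le\sqrt{\theta K+d}+C$. So $K$ is bounded independently of $n$.

(b) Transport the mass $\min(\mu_n(S_j),\mu(S_j))$ within $S_j$, using (a). Transport the rest arbitrarily, at a cost of at most $2\sum_j4^j|\mu_n(S_j)-\mu(S_j)|$. With $t=\mu(S_j)$, we have
$$E|\mu_n(S_j)-t|\le\min\big(2t,\sqrt{t/n}\big)\le2t^{1-\alpha}n^{-\alpha}.$$

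(c) Boundedness of $\omega$ follows from (a). Fix $\varepsilon>0$ and $L\ge1$, and choose $\ell$ with $L\le n\ell^d<2^dL$. An unbalanced cube satisfies $|D|+\mu(D)\le3|\mu(D)-|D||$. By (a), the unbalanced leaves therefore contribute at most $C\eta n^{-\alpha}$ to (4.1).

On the unit cube, $W$ is $d$-Lipschitz in each argument for the total variation norm. Coupling the samples thus gives $e_m(\mu^D)\le\ell^2(e_m(\lambda)+2d\eta_D)$ for a balanced leaf. By Theorem 4.1, $me_m(\lambda)\le(\beta_d+\varepsilon)m^{1-\alpha}+C_\varepsilon$. There are at most $\ell^{-d}$ leaves, and $\sum_D|D|^\alpha\mu(D)^{1-\alpha}\le1$. Hence
$$n^\alpha EW(\mu_n,\bar\mu_n)\le\beta_d+\varepsilon+C_\varepsilon L^{\alpha-1}+CL^\alpha\eta.$$
Combine this with Lemma 4.2. Then let $\eta\to0$, $L\to\infty$ and $\varepsilon\to0$, in this order. □

Condition (T) implies $\sum_j4^j\nu(S_j)^{1/2}<\infty$. Hence $\int\rho^{1-\alpha}$ is finite, by Hölder's inequality, and so is $\mathcal I$. Lemma 2.2 and Theorem 4.3(b) give
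$$0\le ET_n-T\le2e_n(\nu)=O(n^{-\alpha}).\tag{4.3}$$
We next identify the constant.

**Theorem 4.4.** *Assume (T), and let $k$ be the gap of any optimal pair.*

*(a) For every $\varepsilon>0$ there is a finite partition with $\limsup n^\alpha E\mathcal T_k(\nu_n,\bar\nu_n)\le\beta_d\mathcal I+\varepsilon$.*

*(b) $\big(\beta_d\mathcal I-n^\alpha\mathcal T_k(\nu_n,\nu)\big)_+\to0$ in probability.*

**Proof of (a).** By (4.1), the upper limit is at most the sum over the cells of
$$\Theta(A)=\nu(A)^{1-\alpha}\limsup_mm^\alpha E\mathcal T_k\big((\nu^A)_m,\nu^A\big).$$
Let $K$ be a bounded Borel set and $B_0$ a positive definite matrix. Suppose that $k(z,z')\le\langle B_0(z-z'),z-z'\rangle$ whenever $z,z'\in K$ and $|z-z'|\le\tau$. We claim that $K$ has finite partitions with
$$\sum\Theta(A)\le\beta_d(\det B_0)^{1/d}\int_K\rho^{1-\alpha}+\text{an arbitrarily small error}.\tag{4.4}$$

The change of variables $z\mapsto B_0^{1/2}z$ produces the determinant and reduces the claim to $B_0=\mathrm{Id}$. Let $\mu$ be the restriction of $\nu$ to $K$, and cut $K$ along the dyadic cubes $D$ of side $2^{-j}$. On $D$ put $\rho_j=\mu(D)/|D|$, and let $\eta_j$ be the total variation distance between $\mu^D$ and the uniform law on $D$. For large $j$, Theorem 4.3(c) gives
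$$\sum\Theta(A)\le\int\rho_j^{1-\alpha}\big(\beta_d+\omega(\eta_j)\big)\,dz.$$
By Lebesgue's differentiation theorem, $\rho_j\to\rho\mathbf 1_K$ a.e., and $\eta_j\to0$ a.e. on $\{\rho\mathbf 1_K>0\}$. The functions $\rho_j^{1-\alpha}$ are uniformly integrable and have a common bounded support. This proves (4.4).

Take the complement of a large ball as one cell. Its $\Theta$ is small, by Lemma 2.2(b) and Theorem 4.3(b). For a.e. $z$ in the ball, Lemma 2.2(c) provides a rational $\tau>0$ and a rational matrix $B_0>B(z)$ such that $(\det B_0)^{1/d}\le(\det B(z))^{1/d}+\varepsilon$ and $k(z,z+h)\le\langle B_0h,h\rangle$ for $|h|\le\tau$.

There are countably many choices of $(B_0,\tau)$. So the ball splits into finitely many sets with a common choice, and a remainder on which $\int\rho^{1-\alpha}\le\varepsilon$. On the remainder take $B_0=2\,\mathrm{Id}$. Summing (4.4) and using Lemma 2.2(d) proves (a), with $C\varepsilon$ in place of $\varepsilon$.

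**Proof of (b).** Fix $\varepsilon>0$, and choose $L$ so that $L^{-d}E\,Wb_{(0,L)^d}(\mathcal N,\mathrm{Leb})\ge\beta_d-\varepsilon$. Let $\eta\le\varepsilon/(2L^2)$ be small. We use Lemma 2.2(c) and (d), a countable decomposition as above, and inner regularity. They provide finitely many disjoint compact sets $K_i$, positive definite matrices $B_i$, and numbers $\rho_i,\tau>0$ with the following properties, where $|h|_i^2=\langle B_ih,h\rangle$:

* $\nu$ is absolutely continuous on $K_i$, with $\rho_i\le\rho\le(1+\eta)\rho_i$ there;
* $k(z,z')$ and $k(z',z)$ are at least $\min(|z-z'|_i^2,\tau)$ for all $z\in K_i$ and $z'\in\mathbb R^d$;
* $\sum_i(\det B_i)^{1/d}\rho_i^{1-\alpha}|K_i|\ge(1-\varepsilon)\mathcal I$.

Put $r_i^2=(\det B_i)^{1/d}(n\rho_i)^{-\alpha}$. Tile space by open cubes $\Omega$ of side $Lr_i$ for the Euclidean structure $|\cdot|_i$, so that $n\rho_i|\Omega|=L^d$. Keep the cubes whose closure meets $K_i$, and let $U_i$ be the union of their closures. Write $U=\bigcup U_i$ and $K=\bigcup K_i$. By compactness, $(\nu+\mathrm{Leb})(U\setminus K)\to0$.

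For each retained cube define, with distances measured in $|\cdot|_i$,
$$c_\Omega(z,z')=\min\big(|z-z'|_i^2,\ \operatorname{dist}(z,\Omega^c)^2+\operatorname{dist}(z',\Omega^c)^2\big).$$
Rerouting pairs through $\partial\Omega$ shows that $\int c_\Omega\,d\gamma\ge Wb_\Omega(\nu_n,\nu)$ for every coupling $\gamma$ of $\nu_n$ and $\nu$.

For fixed $i$, the sum of the $c_\Omega$ is at most $\min(|z-z'|_i^2,L^2r_i^2)$, and it vanishes unless $z$ or $z'$ is in $U_i$. The sets $U_i$ stay a fixed distance apart. Hence, for large $n$,
$$\sum_\Omega c_\Omega(z,z')\le k(z,z')+Cn^{-\alpha}\big(\mathbf 1_{U\setminus K}(z)+\mathbf 1_{U\setminus K}(z')\big).$$
It follows that $n^\alpha\mathcal T_k(\nu_n,\nu)\ge n^\alpha H_n-o_P(1)$, where $H_n=\sum_\Omega Wb_\Omega(\nu_n,\nu)$.

Mass can be added or removed through the boundary, so $Wb_\Omega$ is $L^2r_i^2$-Lipschitz in each argument for the total variation norm on $\Omega$. By Efron–Stein, $\operatorname{Var}(n^\alpha H_n)=O(1/n)$.

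On $U_i$, we can couple $n\nu_n$ with a Poisson process of intensity $n\rho_i$ so that the expected total variation distance is at most $\sqrt n+n|\nu-\rho_i\mathrm{Leb}|(U_i)$. Also $|\nu-\rho_i\mathrm{Leb}|(U_i)\le\eta\rho_i|K_i|+o(1)$. With the Poisson process and Lebesgue measure in place, each cube contributes at least $r_i^2L^d(\beta_d-\varepsilon)/n$ in expectation. There are at least $n\rho_i|K_i|/L^d$ cubes. Therefore
$$\liminf n^\alpha EH_n\ge(\beta_d-\varepsilon-2L^2\eta)\sum_i(\det B_i)^{1/d}\rho_i^{1-\alpha}|K_i|\ge(\beta_d-2\varepsilon)(1-\varepsilon)\mathcal I.$$
Chebyshev's inequality completes the proof. □

## 5. Limit theorems for the empirical transportation cost

Theorem 3.1 and the classical CLT immediately give our first main result. It contains [6, Theorem 4.1] and the quadratic case of [4, Corollary 4.7].

**Theorem 5.1.** *Let $d\ge1$. Assume (M) and uniqueness of the potential. Then (1.1) holds and $n\operatorname{Var}T_n\to\sigma^2(P,Q)$. If $Q$ also has a fourth moment, $n,m\to\infty$ and $\frac n{n+m}\to\kappa\in[0,1]$, then*
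$$\sqrt{\tfrac{nm}{n+m}}\,\big(W(P_n,Q_m)-EW(P_n,Q_m)\big)\to_wN\big(0,(1-\kappa)\sigma^2(P,Q)+\kappa\sigma^2(Q,P)\big),$$
*again with convergence of variances.*

We now drop uniqueness and center at the true cost. Let $\mathbb G_n=\sqrt n(\nu_n-\nu)$, and let $\mathbb G$ be the centered Gaussian process on $L^2(\nu)$ with covariance $\operatorname{Cov}_\nu$. On functions of $x$ it is the $P$-Brownian bridge. Put $M=\sup_{f\in\mathcal S}\mathbb Gf$, the supremum being taken over a countable dense subset.

**Theorem 5.2.** *Let $P$ and $Q$ be any probabilities on $\mathbb R^d$ that satisfy (T).*

*(a) If $d\le4$, then*
$$\sqrt n\,(T_n-T)\to_wM+\beta_4\,\mathcal I\,\mathbf 1_{\{d=4\}},$$
*with convergence of the first two moments. In particular, $\sqrt n(T_n-ET_n)\to_wM-EM$. These limits are Gaussian, possibly degenerate, if and only if the potential is unique.*

*(b) If $d\ge5$, then $n^{2/d}(T_n-T)\to\beta_d\,\mathcal I$ in $L^2$.*

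**Proof.** If $d\le3$, embed $\mathbb R^d$ in $\mathbb R^4$. This does not change $\mathcal S$, and it makes $\mathcal I=0$. So we may assume $d\ge4$.

For each $f\in\mathcal S$, with gap $k$, Lemma 2.2(a) gives
$$T_n-T=n^{-1/2}\,\mathbb G_nf+\mathcal T_k(\nu_n,\nu).\tag{5.1}$$
If $d=4$, then (4.3) and (5.1) bound $E\max_{\mathcal S'}\mathbb Gf=\lim E\max_{\mathcal S'}\mathbb G_nf$ uniformly over finite sets $\mathcal S'\subset\mathcal S$. Hence $EM<\infty$. Given $\varepsilon>0$, choose $\mathcal S'$ with $E\max_{\mathcal S'}\mathbb Gf\ge EM-\varepsilon$. If $d\ge5$, let $\mathcal S'$ be a singleton. By (5.1) and Theorem 4.4(b),
$$n^\alpha(T_n-T)\ge\Lambda_n-o_P(1),\qquad\Lambda_n=\beta_d\mathcal I+n^{\alpha-1/2}\max_{f\in\mathcal S'}\mathbb G_nf.$$

For the upper bound, fix an optimal pair $(f_0,g_0)$ with gap $k$, and take the partition from Theorem 4.4(a). Let $\Pi$ be conditional expectation in $L^2(\nu)$ given this partition. If $(f_n,g_n)$ is optimal for $(P_n,Q)$, then
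$$T_n=\nu_nf_n+\nu g_n\le W(P_n,y_\#\bar\nu_n)+(\nu-\bar\nu_n)g_n.$$
By Lemma 2.2(a),
$$T_n-T\le\mathcal T_k(\nu_n,\bar\nu_n)+n^{-1/2}\,\mathbb G_nf_0+(\bar\nu_n-\nu)(g_0-g_n).$$
The density of $\sqrt n(\bar\nu_n-\nu)$ with respect to $\nu$ has supremum norm $O_P(1)$. By Lemma 2.3, the $L^1(\nu)$ distance from $g_n$ to the set of optimal $g$ tends to $0$ a.s. Using (2.4), we obtain $n^\alpha(T_n-T)\le\Xi_n+o_P(1)$, where
$$\Xi_n=n^\alpha\mathcal T_k(\nu_n,\bar\nu_n)+n^{\alpha-1/2}\Big(\mathbb G_nf_0+\sup_{f\in\mathcal S}\mathbb G_n\Pi(f-f_0)\Big).$$

The supremum is a Lipschitz function of the finite vector $(\mathbb G_n\mathbf 1_A)_A$. Its mean therefore converges to $E\sup_{\mathcal S}\mathbb G\Pi f$, which is finite. If $d=4$, this limit is at most $EM$ by Jensen's inequality, because $\mathbb G\Pi f$ is the conditional expectation of $\mathbb Gf$ given $(\mathbb G\mathbf 1_A)_A$. In every case,
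$$\limsup E(\Xi_n-\Lambda_n)\le2\varepsilon.$$
The negative part of $\Xi_n-\Lambda_n$ tends to $0$ in probability, and it is bounded in $L^2$ because $\Xi_n\ge n^{\alpha-1/2}\mathbb G_nf_0$. Hence $\limsup E|\Xi_n-\Lambda_n|\le2\varepsilon$.

Thus $n^\alpha(T_n-T)$ lies, up to $o_P(1)$, between two variables that are asymptotically $2\varepsilon$-close in $L^1$. Letting $\varepsilon\to0$ gives the convergence in law in (a) and convergence in probability in (b). Convergence of moments follows from Theorem 3.1 and (4.3).

Finally, suppose that $M$ is Gaussian with variance $s^2\ge0$. For each $f\in\mathcal S$ we have $M\ge\mathbb Gf$ a.s. Comparing upper tails gives $s^2\ge\operatorname{Var}_Pf$, and comparing lower tails gives $s^2\le\operatorname{Var}_Pf$. So the convex set $\mathcal S$ lies on a sphere of $L^2(P)$, and it must be a singleton. The converse is clear. □

For instance, under the hypotheses of [6] with $d=4$,
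$$\sqrt n\,(T_n-T)\to_wN\Big(\beta_4\int(p(x)q(y))^{-1/4}d\pi,\ \sigma^2(P,Q)\Big).$$

Our last result shows that dimension four is the exact threshold, even with centering at the mean. In higher dimension the bias can be large enough to select a potential, and the selected potential can change with $n$.

**Theorem 5.3.** *For every $d\ge5$ there are compactly supported $P$ and $Q$ on $\mathbb R^d$ such that $F_n=\sqrt n(T_n-ET_n)$ does not converge in law.*

**Proof.** It suffices to take $d=5$. Translating $Q$ by a vector $e$ changes $F_n$ into $F_n-2\mathbb G_nh$, where $h(x)=e\cdot x$. We construct $P$, $Q$ and $e$ such that $\operatorname{Cov}(F_n,\mathbb G_nh)$ does not converge. Then $\operatorname{Var}F_n$ fails to converge for $Q$ or for its translate. By the uniform integrability in Theorem 3.1, that pair has no limit law.

By Assouad's theorem [1, Section 4], there is a curve $\psi:[0,1]\to\mathbb R^4$ with
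$$|s-t|^{1/3}\le|\psi(s)-\psi(t)|\le C|s-t|^{1/3}.$$
Let $o_0=(\psi(0),0)$, $o_1=(\psi(1),0)$ and $e=o_0-o_1$. Start from $P=Q=\frac12(\delta_{o_0}+\delta_{o_1})$, and add finitely many atoms at each stage $j\ge1$. At stage $j$ we choose, in order, a small $\varepsilon_j$, a large integer $K$ exceeding the previous ones, a small $\sigma$, and a sample size $n_j$. Put $r=K^{-1/2}$, and call the fifth coordinate the height.

*Geometry of stage $j$.* Let $\mathcal G^-$ be the grid of points having at least four coordinates in $100r\mathbb Z$, and let $\mathcal G^+=\mathcal G^-+r(3,50,50,0,0)$. The two grids are at distance $3r$. A *site* is a pair of points
$$w+r(1,50,0,0,0),\qquad w+r(2,50,0,0,0),\qquad w\in100r\mathbb Z^5.$$
The first point is at distance $r$ from $\mathcal G^-$ and $2r$ from $\mathcal G^+$. For the second point the distances are reversed.

Put $s_0=0$, $s_{K+1}=1$ and $s_i=(i-\frac12)/K$ for $1\le i\le K$. Let $C_i$ be the product of the cube of side $\frac14K^{-1/3}$ centered at $\psi(s_i)$ with the middle third of $J=[2\cdot4^{-j},3\cdot4^{-j}]$. In each $C_i$ keep a connected rectangular piece of each grid and $N$ sites adjacent to both pieces. We can take
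$$N\ge c\,4^{-j}K^{-4/3}r^{-5}=c\,4^{-j}K^{7/6}.$$

For $0\le i\le K$, the *hub* $H_i$ is the connected union of the following sets:

* the piece of $\mathcal G^+$ in $C_i$ and the piece of $\mathcal G^-$ in $C_{i+1}$, when these exist;
* a polygonal line following $\psi([s_i,s_{i+1}])$ within $O(r)$, at the bottom of $J$ for even $i$ and at the top for odd $i$;
* one vertical line of each grid piece, continued to meet this polygonal line;
* the segment $\{\psi(0)\}\times[0,1]$ if $i=0$, and the segment $\{\psi(1)\}\times[0,1]$ if $i=K$.

For large $K$, distinct hubs are at distance at least $3r$. Each site is at distance at least $3r$ from all other sites and from all hubs except its own two. Apart from the two segments, which we regard as belonging to every stage, stage $j$ is at distance at least $4^{-j}\ge3r$ from all later stages.

Give *level* $i/K$ to $H_i$ and to the sites in $C_i$. The first four coordinates of a point of level $s$ are within $C_0K^{-1/3}$ of $\psi(s)$, with $C_0$ independent of $j$ and $K$.

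*Masses.* In each site, one point $a$ receives $P$-mass $m=\varepsilon_j/(NK)$ and the other point $b$ receives $Q$-mass $m$. In $C_i$, the point $a$ is the one nearer to $H_{i-1}$ for even $j$, and the one nearer to $H_i$ for odd $j$.

In each hub choose a finite net that contains the points nearest to the sites, and also $o_0$ or $o_1$ if these lie in the hub. Take it so fine that any two net points are joined by a chain in the net whose squared steps sum to at most $\sigma\le\min(r^2,1/(NK))$. Give the net points equal positive $P$- and $Q$-masses, with sum at most $\varepsilon_j$ and sum of square roots at most $1$. Remove the added mass from $o_0$. Call the resulting measures $P^j$ and $Q^j$.

*Potentials.* There is a constant $\theta\in(0,1]$, independent of $j$, for which the following pairs are feasible. Take $|t|\le\theta$, and put $f=-g=t\cdot\text{level}$ on the hubs. At each site choose any value
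$$f(a)\in[f(H_b),\,f(H_a)+r^2],\qquad g(b)=r^2-f(a),$$
where $H_a$ and $H_b$ are the hubs nearest to $a$ and $b$.

The constraint $f(x)+g(y)\le|x-y|^2$ is immediate for hub points of equal level, within a site, and between a site and its two hubs. For any other pair, let $r$ and $K$ refer to a common stage if there is one, and to the earlier stage otherwise. If the levels are $s$ and $s'$, then $|x-y|\ge3r$ and
$$f(x)+g(y)\le\theta|s-s'|+5r^2.$$
Either $|s-s'|\le(4C_0)^3r^2$, or $|x-y|\ge\frac12|s-s'|^{1/3}$. In both cases $\theta|s-s'|\le\frac49|x-y|^2$ for small $\theta$, so the constraint holds.

These pairs attain equality on the plan that fixes the net points and sends each $a$ to its $b$. So the plan and all these pairs are optimal for $(P^j,Q^j)$.

*Selection.* Let $j$ be even, and work with $(P^j,Q^j)$. Write $[f]=f(o_0)-f(o_1)$, and normalize potentials by $f(o_0)=0$. They are then bounded by a constant independent of $j$. Let $t_i$ be the value of $f$ at a net point of $H_i$, using $o_0$ for $i=0$ and $o_1$ for $i=K$. Every optimal pair has $g=-f$ on the nets and $g(b)=r^2-f(a)$ at the sites. The dual constraints then give
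$$|t_i-t_{i-1}|\le11r^2,\qquad t_i-\sigma\le f(a)\le t_{i-1}+r^2+\sigma\quad(a\in C_i).$$

Let $\xi_x=\mathbb G\mathbf 1_{\{x\}}$ and $U_i=\sum_{a\in C_i}(\xi_a)_+$. The sites of stage $j$ contribute to $\mathbb Gf=\sum_x\xi_xf(x)$ at most
$$\sum_it_i\sum_{a\in C_i}\xi_a+\sum_iU_i(t_{i-1}-t_i+r^2)+\sigma\sum_a|\xi_a|.$$
Summation by parts bounds the first term, uniformly in $f$, by a variable of mean at most $11Kr^2=11$. The third term has mean at most $1$. For the second, the Gaussian Poincaré inequality gives $\operatorname{Var}U_i\le Nm\le1$, while
$$\mathsf u=EU_i=N\sqrt{m(1-m)/2\pi}\ge c\sqrt{\varepsilon_jN/K}\to\infty\quad\text{as }K\to\infty.$$
So the second term is at most $\mathsf u(1+[f])$ plus a variable of mean at most $12$. The remaining atoms contribute at most $C\sum_x|\xi_x|$, whose mean is bounded independently of $K$. If $f^*$ is a maximizer of $\mathbb Gf$, we conclude that
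$$EM\le\mathsf u\,(1+E[f^*])+C_j,$$
with $C_j$ independent of $K$.

On the other hand, take the explicit pair with $t=-\theta$. At the sites of stage $j$, put $f(a)$ at the upper or lower end of its interval according to the sign of $\xi_a$, and keep the other values deterministic. This gives $EM\ge\mathsf u(1+\theta)$. Hence $E[f^*]\ge\theta/2$ for large $K$. For odd $j$ the same argument gives $E[f^*]\le-\theta/2$.

*Conclusion.* Gaussian integration by parts gives
$$\operatorname{Cov}(M,\mathbb Gh)=E\operatorname{Cov}_{P^j}(f^*,h)=\tfrac14|e|^2E[f^*]+O\Big(\sum_i\varepsilon_i\Big).$$
Since $|e|\ge1$, we have $(-1)^j\operatorname{Cov}(M,\mathbb Gh)\ge\theta/10$ if $\sum_i\varepsilon_i$ is small.

For finite supports, $W(\cdot,Q^j)$ is a maximum of finitely many affine functions. So $\sqrt n(T_n-T)=\max_{\mathcal S}\mathbb G_nf$ with probability tending to one (compare [21]). By Theorem 3.1, $\operatorname{Cov}(F_n,\mathbb G_nh)\to\operatorname{Cov}(M,\mathbb Gh)$. We can thus choose $n_j>n_{j-1}$ with
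$$(-1)^j\operatorname{Cov}(F_{n_j},\mathbb G_{n_j}h)>\theta/20.$$
At a fixed sample size, this covariance is continuous for the total variation norm among laws on a fixed ball. If the later $\varepsilon_i$ are small enough, the inequality therefore persists for $P=\lim P^j$ and $Q=\lim Q^j$, for every $j$. These laws have compact supports, and the covariance does not converge. □

**Remark 5.4.** Condition (T) is the exact tail condition for Theorem 5.2(a). Let $P=Q$ give mass $m_j$ to the point $2^j$ of the real line. Then (T) is equivalent to $\sum_j4^j\sqrt{m_j}<\infty$, and
$$T_n\ge\tfrac18\sum_j4^j\,|P_n\{2^j\}-m_j|.$$
If $P$ has a fourth moment but (T) fails, Fatou's lemma gives $\sqrt n\,ET_n\to\infty$. By Theorem 3.1, $\sqrt n(T_n-T)\to\infty$ in probability.

Some cases remain open. We have not proved a two-sample version of Theorem 5.2. When the potential is not unique, we have not determined the behavior of $\sqrt n(T_n-ET_n)$ for $d\le4$ between fourth moments and (T), nor whether a Gaussian limit can occur for $d\ge5$.

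## References

1. Assouad, P. (1983). Plongements lipschitziens dans $\mathbb R^n$. *Bull. Soc. Math. France* **111**, 429–448.
2. Barthe, F. and Bordenave, C. (2013). Combinatorial optimization over two random point sets. *Séminaire de Probabilités XLV*, 483–535.
3. Chizat, L., Roussillon, P., Léger, F., Vialard, F.-X. and Peyré, G. (2020). Faster Wasserstein distance estimation with the Sinkhorn divergence. *NeurIPS* **33**.
4. del Barrio, E., González-Sanz, A. and Loubes, J.-M. (2024). Central limit theorems for general transportation costs. *Ann. Inst. H. Poincaré Probab. Statist.* **60**. arXiv:2102.06379.
5. del Barrio, E., González-Sanz, A., Loubes, J.-M. and Rodríguez-Vítores, D. (2025). Distributional limit theory for optimal transport. arXiv:2505.19104.
6. del Barrio, E. and Loubes, J.-M. (2019). Central limit theorems for empirical transportation cost in general dimension. *Ann. Probab.* **47**, 926–951. arXiv:1705.01299.
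7. Dereich, S., Scheutzow, M. and Schottstedt, R. (2013). Constructive quantization: approximation by empirical measures. *Ann. Inst. H. Poincaré Probab. Statist.* **49**, 1183–1203.
8. Feng, S. (2026). Fluctuations of the quadratic matching cost on the flat torus: dimensions five and higher. arXiv:2610.14304.
9. Feng, S. and Mordant, G. (2026). Fluctuations of the quadratic matching cost on the flat torus: dimensions two, three and four. arXiv:2609.26597.
10. Ford, W. (2026). Quantitative uniqueness of Kantorovich potentials. arXiv:2603.29595.
11. Fournier, N. and Guillin, A. (2015). On the rate of convergence in Wasserstein distance of the empirical measure. *Probab. Theory Related Fields* **162**, 707–738.
12. Goldman, M., Huesmann, M. and Trevisan, D. (2024). Asymptotics for random quadratic transportation costs. arXiv:2409.08612.
13. Huesmann, M. and Wachtel, A. (2026). Asymptotic transportation cost of the optimal matching subject to different boundary conditions. arXiv:2611.17066.
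14. Hundrieser, S., Klatt, M., Staudt, T. and Munk, A. (2022). A unifying approach to distributional limits for empirical optimal transport. arXiv:2202.12790.
15. Malamut, H. and Sylvestre, M. (2023). Convergence rates of the regularized optimal transport: disentangling suboptimality and entropy. arXiv:2306.06940.
16. Manole, T., Balakrishnan, S., Niles-Weed, J. and Wasserman, L. (2024). Plugin estimation of smooth optimal transport maps. *Ann. Statist.* **52**. arXiv:2107.12364.
17. Manole, T. and Niles-Weed, J. (2024). Sharp convergence rates for empirical optimal transport with smooth costs. *Ann. Appl. Probab.* **34**. arXiv:2106.13181.
18. Minty, G. J. (1962). Monotone (nonlinear) operators in Hilbert space. *Duke Math. J.* **29**, 341–346.
19. Moreau, J.-J. (1965). Proximité et dualité dans un espace hilbertien. *Bull. Soc. Math. France* **93**, 273–299.
20. Rockafellar, R. T. (1970). *Convex Analysis*. Princeton University Press.
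21. Sommerfeld, M. and Munk, A. (2018). Inference for empirical Wasserstein distances on finite spaces. *J. R. Stat. Soc. B* **80**, 219–238.
22. Staudt, T., Hundrieser, S. and Munk, A. (2022). On the uniqueness of Kantorovich potentials. arXiv:2201.08316.
23. Villani, C. (2009). *Optimal Transport: Old and New*. Springer.
24. Whitney, H. (1935). A function not constant on a connected set of critical points. *Duke Math. J.* **1**, 514–517.
25. Xu, Y. (2026). Random matching between distinct distributions in two dimensions. arXiv:2610.40509.
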